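# Cantor maximal operators: the optimal exponent in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s\in(0,1)$ we construct a probability measure on a Cantor set in $[1,2]$ of Hausdorff and box dimension $s$ whose maximal operator over all dilations is bounded on $L^p(\mathbb R)$ exactly when $p\ge 1/s$. No measure on a set of dimension $s$ can do better. This settles the question of Łaba and Pramanik on the optimal range of dimensions and exponents for $L^p$ boundedness, including the endpoint. We also construct a measure on a set of box dimension zero that differentiates $L^\infty$.

## 1. Introduction

For a compactly supported probability measure $\mu$ on $\mathbb R$, put
$$A^\mu_rf(x)=\int f(x+ry)\,d\mu(y),\qquad M_\mu f=\sup_{r>0}A_r^\mu|f|.$$
When $\mu$ is a singular measure on $[1,2]$, $M_\mu$ is a one-dimensional analogue of the spherical maximal operator of Stein and Bourgain.

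There is a simple obstruction to boundedness [SS, Lemma 1.2]. Let $I\subset[1,2]$ be an interval, $y_0\in I$, and $f=\mathbf 1_{[-2|I|,2|I|]}$. Taking $r=-x/y_0$ shows that $M_\mu f\ge\mu(I)$ on $[-2,-1]$. So boundedness on $L^p$ forces
$$\mu(I)\le C|I|^{1/p},\qquad\text{and hence}\qquad \dim_H\operatorname{supp}\mu\ge 1/p. \tag{1.1}$$

### Previous results

* Łaba and Pramanik [LP] gave the first singular examples, answering a question of Aversa and Preiss. They obtained every dimension $s\in(2/3,1]$, with $p>(2-s)/s$. They left open whether these ranges are optimal [LP, Remark 3 after Theorem 1.3].
* Shmerkin and Suomala [SS] restated the problem of finding the optimal range of $p$ for given $s$. They obtained every $s>1/2$, with $p>p_0(s)$ for an explicit $p_0(s)<2$. Their exponent equals $1/s$ for $s=1-\frac1{2d}$, $d=2,3,\dots$, and is larger otherwise. (An earlier announcement, reported in [L], stated the range $p>1/s$ for $s=1-1/d$, $d\ge2$.)
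* Łaba [L] treated arbitrarily small dimensions by decoupling, for $p$ about $2/s$. Her estimates lose $\varepsilon$ derivatives and so do not give $L^p$ bounds.
* Dimension alone is not sufficient. In every dimension $s\in(0,1)$, Máthé found Cantor sets for which no bound with $p<\infty$ holds; see [K, §3].

### New results

**Theorem 1.** *For every $s\in(0,1)$ there is a probability measure $\mu$, whose support is a Cantor set in $[1,2]$ of Hausdorff and box dimension $s$, such that $M_\mu$ is bounded on $L^p(\mathbb R)$ if and only if $p\ge1/s$.*

By (1.1), this determines all attainable pairs $(s,p)$ with $0<s<1$. To my knowledge, no $L^p$ bound with $p<\infty$ was known in any dimension $s<1/2$, and the endpoint $p=1/s$ was not known in any dimension.

The next corollary follows by approximating with continuous functions and by taking $f=\mathbf 1_E$.

**Corollary 2.** *Let $\mu$ be as in Theorem 1.*

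1. *For every Borel $f\in L^{1/s}_{\rm loc}$, we have $A^\mu_rf\to f$ almost everywhere as $r\to0^+$.*
2. *Let $E$ be Borel and $\alpha>0$. If for each $x\in X$ there is $r>0$ with $\mu\{y:x+ry\in E\}\ge\alpha$, then $|E|\ge c\,\alpha^{1/s}|X|$, where $|X|$ is outer measure.*

In dimension zero, (1.1) excludes every finite $p$, but a density theorem survives.

**Theorem 3.** *There is a probability measure $\mu$ on a compact subset of $[1,2]$ of box dimension zero such that*
$$|\{M_\mu\mathbf 1_E>\alpha\}|\le C(\alpha)|E|$$
*for all Borel $E$ and all $\alpha>0$. Consequently $A_r^\mu f\to f$ almost everywhere as $r\to0^+$, for every bounded Borel $f$.*

We do not claim that these measures are Ahlfors regular or Salem, as those of [SS] are.

### Method

The random step of our construction resembles the scheme that Fässler and Orponen [FO] used for Moser's curve packing problem. They build an object by independent choices across scales, and use Hoeffding's inequality to make it behave well in all positions at once. They then convert a bound on intersections with sets into an $L^p$ statement. Corollary 2(2) is an analogue of their packing theorem. Concentration is also used in [LP, SS], where the locations of the intervals are random.

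In our problem the object must be chosen before the test set. We randomise the *set of scales at which the Cantor set branches*. Dilations act on scales by shifts, so there are few positions to control (§2). A deterministic entropy argument turns this control into a sharp incidence bound for all test sets (§3). This is the main new step. It draws on the broad–narrow idea of Bourgain and Guth [BG], and on the averaging in Shearer's entropy inequality.

The incidence bound gives a maximal estimate with a subpolynomial loss (§4). We remove the loss by convolving with a zero-dimensional measure (§§5–6), built from Łaba's decoupling idea and Salem's random convolutions.

### Notation

Logarithms and Shannon entropy $H$ are in base 2. Put $[z]_j=2^{-j}\lfloor2^jz\rfloor$. The $j$-th digit of a real number $z$ is $2^j([z]_j-[z]_{j-1})$. Intervals of digit positions are intervals of integers.

For $S\subset\mathbb N=\{1,2,\dots\}$, let $\mu_S$ be the law of $\sum_{j\in S}\epsilon_j2^{-j}$, where the $\epsilon_j$ are independent fair bits. Let $K_S$ be its support. If $S\cap S'=\emptyset$, then $\mu_{S\cup S'}=\mu_S*\mu_{S'}$.

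We write $M_{HL}$ for the Hardy–Littlewood maximal operator, and $N(Z,\delta)$ for the least number of closed intervals of length $\delta$ that cover $Z$.

## 2. A random set of scales

The *blocks* are the intervals $[j^3,(j+1)^3)$, $j\ge1$. If $n=k^{12}$, then $k^4$ blocks meet $[1,n]$, and each has length at most $7k^8$.

**Definition.** Let $0<s<1$. A set $S\subset\mathbb N$ is *$s$-uniform* if it is a union of blocks, has natural density $s$, and has the following property for all large $k$. With $n=k^{12}$ and $\varphi=(\mathbf 1_S-s)\mathbf 1_{[1,n]}$,
$$\sum_{i=1}^n\Big|\frac1{|U|}\sum_{\rho\in U}\varphi(i+\rho)\Big|\le\frac{4n}{\sqrt k}\qquad\text{for every }U\subset k\mathbb Z\text{ with }|U|=k^8. \tag{2.1}$$

Let $\zeta_1,\zeta_2,\dots$ be independent and uniform on $[0,1]$. Let $S(s)$ be the union of the blocks whose index $j$ satisfies $\zeta_j\le s$. These sets increase with $s$.

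**Lemma 4.** *For each $s\in(0,1)$, the set $S(s)$ is almost surely $s$-uniform.*

*Proof.* Put $\Gamma(h)=\sum_i\varphi(i)\varphi(i+h)$. If $|h|\ge7k^8$, the two factors of each nonzero term come from different blocks, so $\mathbb E\,\Gamma(h)=0$. Changing one block changes $\Gamma(h)$ by at most $14k^8$. The bounded differences form of Hoeffding's inequality [M] gives
$$\mathbb P\big(|\Gamma(h)|>n/k\big)\le2\exp\Big(-\frac{2k^{22}}{k^4(14k^8)^2}\Big)=2e^{-k^2/98}.$$
The same bound holds for $\sum_i\varphi(i)$. Only shifts with $|h|<n$ matter. By Borel–Cantelli, almost surely all these sums are at most $n/k$ in absolute value for all large $k$. Since $(k+1)^{12}/k^{12}\to1$, the density is $s$.

For $U$ as in (2.1), each $\rho\in U$ is within $7k^8$ of at most $15k^7$ elements of $U$. Hence
$$\sum_{i\in\mathbb Z}\Big|\frac1{|U|}\sum_{\rho\in U}\varphi(i+\rho)\Big|^2=\frac1{|U|^2}\sum_{\rho,\rho'\in U}\Gamma(\rho-\rho')\le\frac{16n}k.$$
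Cauchy–Schwarz gives (2.1). ∎

## 3. The incidence theorem

In §§3–4, terms $o(n)$ are bounded uniformly in everything except the $s$-uniform set and the Lebesgue exponent.

**Proposition 5.** *Let $S$ be $s$-uniform, $n=k^{12}$, $\delta=2^{-n}$ and $K=K_{S\cap[1,n]}$. Let $|a|\le5$, let $X\subset\delta\mathbb Z\cap[0,1)$, let $r:X\to[1,2)$, and let $E\subset\delta\mathbb Z$ be finite. Put*
$$u(x,y)=[x+r(x)(a+y)]_n.$$
*Let $t$ be a positive integer. If for each $x\in X$ at least $t$ points $y\in K$ satisfy $u(x,y)\in E$, then*
$$|X|\le2^{o(n)}\,(|K|/t)^{1/s}\,|E|.$$

The idea is as follows. Suppose two copies of $K$ meet, and their dilations differ by about $2^{-\rho}$. In coordinates adapted to the first copy, the digits of the second reappear shifted by $\rho$ places. Many such shifts cover the complement of $S$ evenly, by (2.1). If there are few such shifts, the point of intersection almost determines the dilation.

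*Proof.* Assume that $k$ is large and $X\neq\emptyset$. In this proof write $S$ for $S\cap[1,n]$, and put
$$T=[1,n]\setminus S,\qquad L=k^6,\qquad W=k^{10}.$$
Then $\log|K|=|S|$, and $S$ and $T$ together consist of at most $k^4$ intervals.

**Step 1: a common branching profile.** For each $x$ choose $Y_x\subset K$ with $|Y_x|=t$ and $u(x,Y_x)\subset E$. Let $\mathcal I=\{(x,y):x\in X,\ y\in Y_x\}$.

For $(x,y)\in\mathcal I$, let $N_j$ count the $y'\in Y_x$ with $[y']_{jk}=[y]_{jk}$. Thus $N_0=t$ and $N_{n/k}=1$. For $0\le j<n/k$ put
$$g_j=|S\cap(jk,(j+1)k]|,\qquad b_j=\min\{g_j,\lceil\log(N_j/N_{j+1})\rceil\}.$$
There are at most $(k+1)^{n/k}=2^{o(n)}$ sequences $(b_j)$. Fix the most frequent one, and let $\mathcal I_0$ be the set of pairs that have it. Then $|\mathcal I_0|\ge2^{-o(n)}t|X|$, and
$$\text{in }\mathcal I_0,\text{ given }x\text{ and }[y]_{jk},\text{ there are at most }2^{b_j}\text{ values of }[y]_{(j+1)k}. \tag{3.1}$$
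This is clear if $b_j=g_j$. Otherwise each such value accounts for at least a fraction $2^{-b_j}$ of the $N_j$ points.

By telescoping, $\sum b_j\le\log t+n/k$. By (3.1), $|\mathcal I_0|\le|X|2^{\sum b_j}$. Therefore
$$\sum_j b_j=\log t+o(n),\qquad D:=|S|-\sum_jb_j=\log(|K|/t)+o(n). \tag{3.2}$$

**Step 2: the first scale at which the dilations spread out.** Let $u\in E$ and $\rho\in k\mathbb Z\cap[0,n]$. For a half-open dyadic interval $Q\subset[1,2)$ of length $2^{-\rho}$, put
$$m_u(Q)=|\{(x,y)\in\mathcal I_0:u(x,y)=u,\ r(x)\in Q\}|.$$
If $\rho<n$, the *children* of $Q$ are its $2^k$ dyadic subintervals of length $2^{-\rho-k}$. Fix a child $Q_u^*$ that maximises $m_u$.

Let $(x,y)\in\mathcal I_0$, $u=u(x,y)$, and $\rho\in k\mathbb Z\cap[0,n)$. Let $Q\ni r(x)$ have length $2^{-\rho}$. Call $\rho$ a *departure* of $(x,y)$ if the child containing $r(x)$ is neither $Q_u^*$ nor adjacent to it.

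Let $[lW,(l+1)W)$, with $l\ge0$ an integer, be the first such window that contains at least $k^8$ departures. Put $\rho_0=\min\{n,(l+2)W\}$. If there is no such window, put $\rho_0=n$. When $\rho_0<n$, let $U$ consist of the first $k^8$ departures in the window. When $\rho_0=n$, let $U=\emptyset$. Thus
$$W<\rho_0-\rho\le2W\qquad(\rho\in U). \tag{3.3}$$

There are at most $k^22^{k^9}+1$ possibilities for $(\rho_0,U)$. Fix the most frequent one, and let $\mathcal I_1\subset\mathcal I_0$ be the corresponding set. From now on $(x,y)$ is uniformly distributed on $\mathcal I_1$, and
$$u=u(x,y),\qquad R=[r(x)]_{\rho_0}.$$
We have
$$H(x,y)=\log|\mathcal I_1|\ge\log|X|+\log t-o(n). \tag{3.4}$$

The number of departures below $\rho_0$ is at most $k^2k^8+2k^9\le3k^{10}$. Given $u$, we can describe $R$ level by level. At each level we record whether the child is $Q_u^*$, its left neighbour, its right neighbour, or none of these. In the last case we spend $k$ more bits to name it. This uses at most $2n/k+3k^{11}=o(n)$ bits. Hence
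$$H(u,R)\le\log|E|+o(n). \tag{3.5}$$

**Step 3: auxiliary copies through $u$.** Let $\rho\in U$, and let $Q\ni r(x)$ have length $2^{-\rho}$. Choose $(x_\rho,y_\rho)$ uniformly among the pairs in $\mathcal I_0$ with $u(x_\rho,y_\rho)=u$ and $r(x_\rho)\in Q_u^*$. Since $\rho$ is a departure and $R$ lies in the same child as $r(x)$,
$$2^{-\rho-k}\le|r(x_\rho)-R|\le2^{-\rho}. \tag{3.6}$$

A value of $(x_\rho,y_\rho)$ determines $u$ and $Q$. Its probability is therefore at most
$$\frac{m_u(Q)}{|\mathcal I_1|}\cdot\frac1{m_u(Q_u^*)}\le\frac{2^k}{|\mathcal I_1|}.$$
Also $H(x_\rho)\le\log|X|$, and $H(R\mid x_\rho)\le\rho_0-\rho\le2W$. Thus
$$H(y_\rho\mid x_\rho,R)\ge\log|\mathcal I_1|-k-\log|X|-2W\ge\log t-o(n).$$

For an interval $J=(\eta,\eta']\subset(0,n]$ with endpoints in $k\mathbb Z$, put
$$b(J)=\sum_{\eta\le jk<\eta'}b_j,\qquad e_\rho(J)=b(J)-H\big([y_\rho]_{\eta'}\mid x_\rho,R,[y_\rho]_\eta\big).$$
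By (3.1), $e_\rho\ge0$. By the chain rule, $e_\rho$ is additive over adjacent intervals. The last estimate and (3.2) give $e_\rho((0,n])=o(n)$. So
$$\sum_Je_\rho(J)=o(n)\quad\text{for any family of disjoint such intervals }J. \tag{3.7}$$

**Step 4: the digits of $v=u/R$.** Let $F(\eta,\eta')$ be the random variable that records $R$, $\lfloor v\rfloor$, and the digits of $v$ in the positions
$$(S\cap[1,\eta])\cup(T\cap[1,\eta']).$$
To treat all copies together, write $(x_{\rho_0},y_{\rho_0})=(x,y)$. For $\rho\in U\cup\{\rho_0\}$ and $0\le\eta\le n$, put
$$Z_{\rho,\eta}=(x_\rho,R,[y_\rho]_\eta),\qquad z=y_\rho-[y_\rho]_\eta,\qquad\theta=\frac{r(x_\rho)}R-1.$$
Then $0\le z<2^{-\eta}$, $|\theta|\le2^{-\rho}$, and
$$v=c+z+\theta z+O(\delta),\qquad c=\frac{x_\rho+r(x_\rho)(a+[y_\rho]_\eta)}R. \tag{3.8}$$
Both $c$ and $\theta$ are determined by $Z_{\rho,\eta}$. We claim that
$$H\big(F(\eta,\eta+\rho)\mid Z_{\rho,\eta}\big)=O(k^4). \tag{3.9}$$

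Fix $Z_{\rho,\eta}$. By (3.8), $[v]_\eta$ has $O(1)$ possible values. Let $(j,j']$ be a maximal interval of $T\cap(\eta,\eta+\rho]$. The digits of $z$ vanish there, so $z$ modulo $2^{-j}$ lies in $[0,2^{-j'})$. Also $|\theta z|+\delta=O(2^{-j'})$. Hence $v\equiv c+O(2^{-j'})$ modulo $2^{-j}$, and the digits of $v$ in $(j,j']$ have $O(1)$ possible joint values. There are at most $k^4$ such intervals, which proves (3.9).

**Step 5: the chain rule.** Put
$$F_i=F(iL,\rho_0+iL),\qquad G_i=F((i+1)L,\rho_0+iL).$$
Each term of the sequence $F_0,G_0,F_1,G_1,\dots,F_{n/L}$ determines the previous one, and the last is a function of $(u,R)$. By (3.5),
$$\log|E|+o(n)\ge H(F_0)+\sum_{0\le i<n/L}H(G_i\mid F_i)+\sum_{0\le i<n/L}h_i, \tag{3.10}$$
where $h_i=H(F_{i+1}\mid G_i)\in[0,L]$. We estimate the three terms in turn, using the general inequality
$$H(G\mid F)\ge H(Y\mid Z)-H(F\mid Z)-H(Y\mid G,Z). \tag{3.11}$$
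It follows from $H(Y|Z)\le H(G|Z)+H(Y|G,Z)$ and $H(G|Z)\le H(F|Z)+H(G|F)$.

*(a) The initial digits.* Let $K'=K_{S\cap[1,\rho_0]}$. This set is a direct sum of at most $k^4$ arithmetic progressions, so $|K'-K'|\le2^{k^4}|K'|$. Given $F_0$, the number $[v]_{\rho_0}$ lies in a known translate of $K'$. Moreover $[y]_{\rho_0}\in K'$, and
$$x/R+a=v-y+O(2^{-\rho_0}).$$
So, given $F_0$, there are $O(2^{k^4}|K'|2^{n-\rho_0})$ possible values of $x$. Therefore
$$H(F_0)\ge H(x)-|S|-|T\cap(\rho_0,n]|-o(n). \tag{3.12}$$

*(b) The digits in $S$.* Since $\rho_0\ge L$, the variable $G_i$ determines $R$ and $[v]_{(i+1)L}$. Together with $x$, it leaves $O(1)$ possibilities for $[y]_{(i+1)L}$. Apply (3.11) and (3.9) with $Z=Z_{\rho_0,iL}$. As $R$ is a function of $x$, this gives
$$H(G_i\mid F_i)\ge H\big([y]_{(i+1)L}\mid x,[y]_{iL}\big)-O(k^4).$$
Since $k^4n/L=o(n)$, summing gives
$$\sum_iH(G_i\mid F_i)\ge H(y\mid x)-o(n). \tag{3.13}$$

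*(c) The remaining digits in $T$.* We claim that
$$\sum_ih_i\ge|T\cap(\rho_0,n]|-\frac{1-s}sD-o(n). \tag{3.14}$$
This is trivial if $\rho_0=n$. Assume $\rho_0<n$, so that $|U|=k^8$.

Put $\sigma_i=\rho_0+iL$ and $J_i=(\sigma_i,\sigma_i+L]$. Suppose $J_i\subset T$. Let $\rho\in U$ and $\eta=\sigma_i-\rho$. By (3.3), $\eta\ge(i+1)L$, so $G_i$ is a function of $F(\eta,\eta+\rho)$. By (3.9),
$$H(G_i\mid Z_{\rho,\eta})=O(k^4).$$

The variable $F_{i+1}$ contains the digits of $v$ in $J_i$, and the digits of $z$ vanish in $J_i$. So by (3.8), the pair $(F_{i+1},Z_{\rho,\eta})$ determines $\theta z$ modulo $2^{-\sigma_i}$, up to an error $O(2^{-\sigma_i-L})$.

Now $|\theta z|\le2^{-\sigma_i}$, and $|\theta|\ge2^{-\rho-k-1}$ by (3.6). Thus $z$ is confined to $O(1)$ intervals of length $O(2^{-\eta-L+k})$, and
$$H\big([y_\rho]_{\eta+L}\mid F_{i+1},Z_{\rho,\eta}\big)\le k+O(1).$$
Inequality (3.11) now yields
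$$h_i\ge b(J_i-\rho)-e_\rho(J_i-\rho)-O(k^4)\qquad(J_i\subset T,\ \rho\in U). \tag{3.15}$$

To average (3.15) over $\rho$, define $d,\beta:\mathbb Z\to[0,1]$ by
$$d=1-h_i/L\ \text{ on each }J_i\subset T,\qquad\beta=1-b_j/g_j\ \text{ on each nonempty }S\cap(jk,(j+1)k].$$
Both functions are zero elsewhere. Then $\sum\beta=D$. If $J_i\subset T$ and $J_i-\rho\subset S$, then (3.15) says
$$\sum_{j\in J_i}d(j)\le\sum_{j\in J_i-\rho}\beta(j)+e_\rho(J_i-\rho)+O(k^4).$$
At most $k^4$ of the disjoint intervals $J_i-\rho$ meet both $S$ and $T$, and $k^4L=o(n)$. Summing over $i$ and using (3.7), we get for every $\rho\in U$
$$\sum_jd(j)\mathbf 1_S(j-\rho)\le\sum_j\beta(j)\mathbf 1_T(j+\rho)+o(n).$$

On the support of $d$ we have $\mathbf 1_S(j-\rho)=s+\varphi(j-\rho)$. Everywhere we have $\mathbf 1_T\le1-s-\varphi$. Average over $\rho\in U$, and apply (2.1) to $U$ and to $-U$. This gives
$$s\sum_jd(j)\le(1-s)D+o(n).$$
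The intervals $J_i\subset T$ cover all but at most $k^4L$ points of $T\cap(\rho_0,n]$. This proves (3.14).

Finally, insert (3.12), (3.13) and (3.14) into (3.10). By (3.4) and (3.2),
$$\log|E|\ge H(x,y)-|S|-\frac{1-s}sD-o(n)\ge\log|X|-\frac1s\log\frac{|K|}t-o(n).\qquad∎$$

## 4. A maximal estimate with subpolynomial loss

Fix an $s$-uniform set $S$. For any $n\ge1$, again put $\delta=2^{-n}$ and $K=K_{S\cap[1,n]}$. Define
$$B^{a}_{n,r}f(x)=\int|f(x+r(a+y))|\,d\mu_{S\cup(n,\infty)}(y)=\frac1{|K|}\sum_{y\in K}\frac1\delta\int_0^\delta|f(x+r(a+y+z))|\,dz.$$

**Lemma 6.** *If $1/s<p<\infty$ and $|a|\le5$, then $\|\sup_{r>0}B^a_{n,r}f\|_p\le2^{o(n)}\|f\|_p$.*

*Proof.* For $n'\le n$ we have $\mu_{S\cup(n,\infty)}\le2^{n-n'}\mu_{S\cup(n',\infty)}$. So we may assume $n=k^{12}$. We may also assume $f\ge0$.

*Dilations in $[1,2)$.* For functions on $\delta\mathbb Z$, put
$$\mathcal Bg(x)=\sup_{1\le r<2}\frac1{|K|}\sum_{y\in K}\big|g([x+r(a+y)]_n)\big|.$$
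This depends only on the values of $g$ within distance $13$ of $x$. Apply Proposition 5 on each unit interval, with $t=\lceil\alpha|K|\rceil$, and sum. We obtain
$$|\{\mathcal B\mathbf 1_E>\alpha\}|\le2^{o(n)}\alpha^{-1/s}|E|.$$
Since $\mathcal B$ is a contraction on $\ell^\infty$, restricted weak type interpolation gives $\|\mathcal B\|_{\ell^p\to\ell^p}\le2^{o(n)}$.

Take $g(u)=\delta^{-1}\int_u^{u+4\delta}f$. Then $\delta\sum g^p\le C\|f\|_p^p$, and $B^a_{n,r}f(x)\le\mathcal Bg([x]_n)$ for $1\le r<2$. This proves the bound for the supremum over $[1,2)$. By scaling, it holds for each range $2^{-j}\le r<2^{1-j}$.

*All dilations.* Fix $\alpha>0$, and let $Q$ run over the maximal dyadic intervals on which the average of $f$ exceeds $\alpha$. Then $\sum|Q|\le\alpha^{-p}\|f\|_p^p$. Let $f_j$ be the restriction of $f$ to the union of those $Q$ with $2^{-j-n}<|Q|\le2^{-j}$. Thus $\sum_j\|f_j\|_p^p\le n\|f\|_p^p$.

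Let $x\notin\bigcup25Q$ and $2^{-j}\le r<2^{1-j}$. The intervals with $|Q|>2^{-j}$ do not contribute to $B^a_{n,r}f(x)$. After all $Q$ with $|Q|>2^{-j-n}$ are removed, the rest of $f$ has average at most $2\alpha$ on each dyadic interval of length $2^{-j-n}$. It therefore has average at most $6\alpha$ on each interval of length $r\delta$. So
$$B^a_{n,r}f(x)\le B^a_{n,r}f_j(x)+6\alpha.$$
It follows that
$$\Big|\Big\{\sup_{r>0}B^a_{n,r}f>7\alpha\Big\}\Big|\le(25+n2^{o(n)})\,\alpha^{-p}\|f\|_p^p.$$
This holds for every $p>1/s$. Interpolation with $L^\infty$ completes the proof. ∎

Fix a smooth even function $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $P_{\le j}$ have Fourier multiplier $\chi(2^{-j}\xi)$, and put $P_j=P_{\le j}-P_{\le j-1}$. For a probability measure $\sigma$ and $n\ge1$, define
$$M_n^\sigma f=\sup_{j\in\mathbb Z}\ \sup_{2^{-j}\le r<2^{1-j}}|A_r^\sigma P_{n+j}f|.$$
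The standard kernel estimate
$$|P_{\le l}f(x+z)|+2^{-l}|(P_{\le l}f)'(x+z)|\le C(1+2^l|z|)M_{HL}f(x)$$
has three consequences for probability measures $\sigma,\sigma'$ on $[0,4]$. The first two are
$$M_\sigma f\le CM_{HL}f+\sum_{n\ge1}M_n^\sigma f\qquad(0\le f\in C_c^\infty), \tag{4.1}$$
$$M_n^\sigma f\le C2^nM_{HL}f. \tag{4.2}$$
For the third, suppose $\sigma$ and $\sigma'$ are the laws of random variables that differ by at most $2^{1-3n}$. Then the mean value theorem gives
$$M_n^\sigma f\le M_n^{\sigma'}f+C2^{-n}M_{HL}f. \tag{4.3}$$

**Proposition 7.** *If $S$ is $s$-uniform and $1/s<p<\infty$, then $\|M_n^{\mu_S*\tau}\|_{L^p\to L^p}\le2^{o(n)}$, uniformly over probability measures $\tau$ on $[0,4]$.*

*Proof.* For $2^{-j}\le r<2^{1-j}$, the kernel of $P_{n+j}$ decays rapidly at scale $r\delta$. Hence
$$|A_r^{\mu_S*\tau}P_{n+j}f|\le C\sum_{l\in\mathbb Z}(1+|l|)^{-10}\int B_{n,r}^{a+l\delta}f\,d\tau(a).$$
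For $|l|\le1/\delta$, use Lemma 6. For $|l|>1/\delta$, use the trivial bound $B_{n,r}^{a+l\delta}f\le C|l|M_{HL}f$. Minkowski's inequality finishes the proof. ∎

## 5. Smoothing measures of small dimension

The first lemma is classical [Sa]. We include the proof because we need box dimension.

**Lemma 8.** *For each $\varepsilon\in(0,1)$ there are $\kappa\in(0,1/2)$ and a compactly supported probability measure $\nu'$ on $[0,\infty)$ with $\overline{\dim}_B\operatorname{supp}\nu'\le\varepsilon$ and $|\widehat{\nu'}(\xi)|\le C(1+|\xi|)^{-\kappa}$.*

*Proof.* Put $\lambda_j=2^{2^j}$ and $N_j=\lceil\lambda_j^{\varepsilon/4}\rceil$. Let $\omega_j$ be the empirical measure of $N_j$ independent uniform points of $[0,\lambda_j^{-1/2}]$.

For $\lambda_j\le|\xi|\le\lambda_{j+1}$, the mean of $\widehat{\omega_j}(\xi)$ is $O(\lambda_j^{-1/2})$. By Hoeffding's inequality, the deviation from the mean exceeds $N_j^{-1/3}$ with probability at most $4\exp(-N_j^{1/3}/4)$. Take a union bound over a $\lambda_j^{-1}$-net, which has $O(\lambda_j^3)$ points, and note that $\widehat{\omega_j}$ is $2\pi$-Lipschitz. For all large $j$ we obtain a choice with $|\widehat{\omega_j}|\le C\lambda_j^{-\varepsilon/12}$ on this range.

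The convolution $\nu'$ of these measures has the required decay, with $\kappa=\varepsilon/24$. If $\lambda_{J+1}^{-1/2}\le\delta<\lambda_J^{-1/2}$, then
$$N(\operatorname{supp}\nu',\delta)\le C\prod_{j\le J}N_j\le C2^J\lambda_J^{\varepsilon/2}\le C\delta^{-\varepsilon}\log(1/\delta).\qquad∎$$

Fix a Schwartz function $\psi$ with $\operatorname{supp}\widehat\psi\subset[-1,1]$ and $|\psi|\ge1$ on $[1,2]$. Say that a Schwartz function $f$ *has frequency $\lambda$* if $\widehat f$ is supported in $\lambda/2\le|\xi|\le2\lambda$. The next lemma is a version of the estimate in [L] for even exponents.

**Lemma 9.** *Let $h\ge2$ be an integer, $q=2h$ and $\gamma>0$. There is a probability measure $\nu''$ on $[0,1]$ with $\overline{\dim}_B\operatorname{supp}\nu''\le1/h$ such that*
$$\iint_{\mathbb R^2}|\psi(r)A_r^{\nu''}f(x)|^q\,dx\,dr\le C\lambda^{-1+\gamma}\|f\|_q^q$$
*whenever $f$ has frequency $\lambda\ge1$.*

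*Proof.* For a prime $P>h$, put $B=10h(hP)^h$ and
$$\mathcal D=\Big\{10h\sum_{i=1}^h(z^i\bmod P)(hP)^{i-1}:z=0,\dots,P-1\Big\}\subset[0,B-1].$$
A sum of $h$ elements of $\mathcal D$ determines the first $h$ power sums of the corresponding $z$'s modulo $P$. By Newton's identities it determines the summands up to order. Distinct sums differ by at least $10h$.

Take $P$ so large that $h!P^{-h}\le B^{-1+\gamma}$. Let $\nu''$ be the law of $\sum_{i\ge1}d_iB^{-i}$, with the $d_i$ independent and uniform on $\mathcal D$. Its support has upper box dimension at most $\log P/\log B\le1/h$.

Split $\widehat f$ smoothly into $O(B)$ pieces. We may then assume that it is supported in $|\xi-\xi_0|\le|\xi_0|/B$, where $|\xi_0|\sim\lambda$. Put
$$\Phi_{j,c}(x,r)=\psi(r)\int f\big(x+r(c+B^{-j}y)\big)\,d\nu''(y).$$
Then $\Phi_{j,c}=P^{-1}\sum_{d\in\mathcal D}\Psi_d$, where $\Psi_d=\Phi_{j+1,\,c+dB^{-j-1}}$.

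Let $(\xi,\zeta)$ be the variables dual to $(x,r)$. On the support of $\widehat{\Psi_d}$ we have $|\zeta-\xi(c+B^{-j-1}(d+y))|\le1$ for some $y\in[0,1]$. If $B^{j+1}\le|\xi_0|$, this implies
$$\big|B^{j+1}(\zeta-c\xi)/\xi_0-d\big|\le3.$$
Hence two products $\Psi_{d_1}\cdots\Psi_{d_h}$ are orthogonal unless their indices agree up to order. By Cauchy–Schwarz and Hölder,
$$\|\Phi_{j,c}\|_q^q\le P^{-2h}h!\sum_{d_1,\dots,d_h}\|\Psi_{d_1}\cdots\Psi_{d_h}\|_2^2\le h!P^{-h}\max_d\|\Psi_d\|_q^q.$$
Iterate this $\log_B\lambda+O(1)$ times, starting from $\Phi_{0,0}$. Finish with $\|\Phi_{j,c}\|_q\le\|\psi\|_q\|f\|_q$. ∎

Convolving the two measures turns the loss $\lambda^\gamma$ into a gain.

**Proposition 10.** *Let $0<\varepsilon<1$ and $p<\infty$. There are a finite $q>\max(p,2)$, constants $C,c>0$, and a probability measure $\nu$ on $[0,\varepsilon]$ such that*
$$N(\operatorname{supp}\nu,\delta)\le\delta^{-\varepsilon}\quad(0<\delta\le1),\qquad\|M_n^{\nu*\tau}\|_{L^q\to L^q}\le C2^{-cn}\quad(n\ge1),$$
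*for every probability measure $\tau$ on $[0,4]$.*

*Proof.* Take $\nu'$ and $\kappa$ from Lemma 8, applied with $\varepsilon/3$. Take $\nu''$ from Lemma 9, with $h>3/\varepsilon$, $q=2h>p$ and $\gamma=\kappa$.

Compose $A_r^{\nu'}$ with a smooth cutoff to $|\xi|\sim\lambda$, and interpolate between $L^2$ and $L^\infty$. For $g$ of frequency $\lambda$ this gives
$$\|A_r^{\nu'}g\|_q^q\le C(1+|r|\lambda)^{-2\kappa}\|g\|_q^q.$$
Apply this to $g=A_r^{\nu''}f$, and note that $|r\psi(r)|^q(1+|r|\lambda)^{-2\kappa}\le C\lambda^{-2\kappa}$. For $\nu=\nu'*\nu''$ and $f$ of frequency $\lambda\ge1$, Lemma 9 yields
$$\iint|r\psi(r)^2A_r^\nu f(x)|^q\,dx\,dr\le C\lambda^{-1-\kappa}\|f\|_q^q. \tag{5.1}$$

The support of $\nu$ has upper box dimension less than $\varepsilon$. Replace $\nu$ by a sufficiently small dilate. Then it is supported in $[0,\varepsilon]$ and satisfies the covering bound with constant $1$. By rescaling $x$, (5.1) still holds with a new constant. It also holds for $\nu*\tau$, because $A_r^\tau$ is a contraction on $L^q$.

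For fixed $x$, the function $r\mapsto r\psi(r)^2A_r^{\nu*\tau}f(x)$ has Fourier support in $[-12\lambda,12\lambda]$. Bernstein's inequality in $r$ therefore gives
$$\Big\|\sup_{1\le r\le2}|A_r^{\nu*\tau}f|\Big\|_q^q\le C\lambda^{-\kappa}\|f\|_q^q.$$
By scaling, and since $q\ge2$,
$$\|M_n^{\nu*\tau}f\|_q^q\le C2^{-\kappa n}\sum_j\|P_{n+j}f\|_q^q\le C2^{-\kappa n}\|f\|_q^q.\qquad∎$$

## 6. Proofs of the theorems

### Proof of Theorem 1

Put $p=1/s$, and choose $1>s_1>s_2>\cdots$ with $s_i\to s$. By Lemma 4 there are sets $S_1\supset S_2\supset\cdots$ such that $S_i$ is $s_i$-uniform. Let $\nu_i$ and $q_i>p$ be given by Proposition 10 with $\varepsilon=2^{-i}$.

Interpolate between Proposition 7, at an exponent in $(1/s_i,p)$, and Proposition 10, at $q_i$. The exponential gain beats the loss $2^{o(n)}$. So there are integers $n_1<n_2<\cdots$ such that
$$\|M_n^{\mu_{S_i}*\nu_i*\tau}\|_{L^p\to L^p}\le n^{-2}\qquad(n\ge n_i). \tag{6.1}$$
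This holds for every probability measure $\tau$ for which $\nu_i*\tau$ and $\mu_{S_i}*\tau$ are supported in $[0,4]$.

**The measure.** Move each point of $\operatorname{supp}\nu_i$ by at most $2^{-3n_{i+1}}$ into a finite subset of $\operatorname{supp}\nu_i$. Call the image measure $\tilde\nu_i$. Put
$$S^*=\bigcup_i\big(S_i\cap[1,3n_{i+1}]\big).$$
Let $\mu$ be the law of
$$2+Y+\sum_{i\ge1}V_i,$$
where $Y\sim\mu_{S^*}$ and $V_i\sim\tilde\nu_i$ are independent. It is supported in $[2,4]$.

**Boundedness.** Let $n_i\le n<n_{i+1}$. Let $\tau_i$ be the law of $2+Y'+\sum_{j\ne i}V_j$, with an independent $Y'\sim\mu_{S^*\setminus S_i}$. Then (6.1) applies with $\tau=\tau_i$.

The sets $S^*$ and $S^*\cup S_i$ agree up to position $3n_{i+1}$. So $\mu$ and $\mu_{S_i}*\nu_i*\tau_i$ are the laws of random variables in $[2,4]$ that differ by at most $2^{1-3n}$. By (4.3) and (6.1),
$$\|M_n^\mu\|_{L^p\to L^p}\le n^{-2}+C2^{-n}\qquad(n\ge n_1).$$
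With (4.1) and (4.2), this proves $\|M_\mu f\|_p\le C\|f\|_p$ for nonnegative $f\in C_c^\infty$.

Uniform and monotone approximation extend the bound to nonnegative lower semicontinuous functions. For Borel $f\in L^p$, the function $|f|$ is dominated everywhere by such a function of nearly the same norm, so the bound holds for $f$ too. Interpolation with $L^\infty$ gives all larger exponents.

**Dimension.** For every $i$ the set $S^*\setminus S_i$ is finite. So $S^*$ has upper density at most $s$, and $\overline{\dim}_BK_{S^*}\le s$.

Let $Z=\sum_i\operatorname{supp}\tilde\nu_i$. Fix $i_0$, let $\delta$ be small, and put $J=\lceil\log(1/\delta)\rceil$. The first $i_0$ summands of $Z$ are finite sets. The sum of the summands with $i>J$ has diameter at most $\delta$. Cover each remaining summand by intervals of length $\delta/J$. This gives
$$N(Z,2\delta)\le C(i_0)\prod_{i_0<i\le J}(J/\delta)^{2^{-i}}\le C(i_0)(J/\delta)^{2^{-i_0}}.$$
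Since $i_0$ is arbitrary, $Z$ has box dimension zero. Hence $\operatorname{supp}\mu=2+K_{S^*}+Z$ has upper box dimension at most $s$.

Finally, dilate $\mu$ by $1/2$. This puts its support in $[1,2]$ and leaves $M_\mu$ unchanged. By (1.1), $\mu$ has no atoms and its support has Hausdorff dimension at least $s$. So the support is a Cantor set with Hausdorff and box dimension $s$. By (1.1) again, $M_\mu$ is unbounded for every exponent below $1/s$. ∎

### Proof of Theorem 3

Take $\nu_i$ and $q_i>2$ from Proposition 10 with $\varepsilon=2^{-i}$. Let $\mu$ be the law of $2+\sum V_i$, with $V_i\sim\tilde\nu_i$ as above, for a sequence $(n_i)$ to be chosen. Its support $2+Z$ has box dimension zero. By Proposition 10 and (4.3), we can choose the $n_i$ so that
$$\|M_n^\mu\|_{L^{q_i}\to L^{q_i}}\le n^{-3}\qquad(n_i\le n<n_{i+1}).$$
For $f\in C_c^\infty$ with $0\le f\le1$, Chebyshev's inequality then gives
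$$|\{M_n^\mu f>n^{-2}\}|\le n^{-2}\|f\|_1\qquad(n\ge n_1).$$
Choose $m\ge n_1$ with $\sum_{n\ge m}n^{-2}<\alpha/2$. By (4.1) and (4.2),
$$|\{M_\mu f>\alpha\}|\le|\{C2^mM_{HL}f>\alpha/2\}|+\sum_{n\ge m}n^{-2}\|f\|_1\le C(\alpha)\|f\|_1.$$
Monotone approximation gives the stated bound for open $E$, and outer regularity gives it for all Borel $E$.

For differentiation, we may assume that $|f|\le1$ and that $f$ has compact support. By Lusin's theorem, $f$ agrees with a continuous function bounded by $1$ outside a set $E$ of arbitrarily small measure. Then
$$\limsup_{r\to0^+}|A_r^\mu f-f|\le2M_\mu\mathbf 1_E+2\cdot\mathbf 1_E.$$
So the left side exceeds $2\alpha$ only on a set of outer measure at most $(C(\alpha)+1)|E|$. Let $|E|\to0$ and then $\alpha\to0$. Dilating $\mu$ by $1/2$ completes the proof. ∎
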